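\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\mean}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Discrepancy and diffusion in linearly repetitive Lorentz gases}
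\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a planar Lorentz gas with finite horizon converges, under diffusive scaling, to a non-degenerate Brownian motion whenever its scatterers are arranged in a linearly repetitive way. For the Penrose tiling this was conjectured by Sz\'asz. The billiard is reduced to an elliptic operator on the set of scatterers, which is then homogenized at a polynomial rate by iterating a discrepancy bound of Lagarias--Pleasants type. A variant of the argument gives a quenched invariance principle for ergodic random configurations of finite local complexity.
\end{abstract}

\section{Introduction}\label{sec:intro}

The Lorentz gas, in which a point particle moves at unit speed and reflects elastically off fixed convex scatterers, is the basic mechanical model of diffusion. For periodic planar configurations with bounded free flights, Bunimovich and Sinai proved that the rescaled trajectory converges to a Brownian motion \cite{BS}, see also \cite{CM}. Their proof passes to a billiard on a torus, which is not possible for a quasicrystal. Here we treat linearly repetitive configurations, a class that includes those derived from primitive self-similar tilings of finite local complexity \cite{So}. Our motivation is the conjecture of Sz\'asz \cite{Sz} that a Lorentz gas built on a Penrose tiling converges to an isotropic Brownian motion.

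A \emph{configuration} is a locally finite union $\OO=\bigcup_i O_i\subset\R^2$ of disjoint compact convex \emph{scatterers}, whose boundaries are $C^\infty$ and have positive curvature. We assume that there are finitely many scatterers up to translation, and that their centroids $x_i$ are relatively dense. Let $B_r$ be the disc of radius $r$ about the origin. The \emph{$r$-patch} at $x\in\R^2$ is $(\OO-x)\cap B_r$. The configuration has \emph{finite local complexity (FLC)} if for each $r$ only finitely many $r$-patches occur at centroids. It has \emph{finite horizon} if the segments that avoid $\OO$ have bounded length. We write $q(t)$ for the position of the particle at time $t$.

\begin{definition}
A configuration is \emph{linearly repetitive} if there is $C_{\rm rep}\ge1$ such that, for all $r\ge1$ and $x,y\in\R^2$, the $r$-patch at $x$ is also the $r$-patch at some point within distance $C_{\rm rep}r$ of $y$. Such a configuration has FLC.
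\end{definition}

Little is known about diffusion in the absence of periodicity. Dolgopyat, Sz\'asz and Varj\'u proved the invariance principle for configurations that are periodic outside a bounded set \cite{DSV}. Lenci showed that a recurrent aperiodic gas is ergodic, and that recurrence is topologically typical \cite{L1,L2}. Simplified random models, and loss of memory in random gases with special gates between cells, are studied in \cite{AL,DL}. Quasicrystalline and Poisson configurations have been treated in limits where the scatterers shrink to points \cite{MS,LT}. For the simple random walk on a Penrose tiling, the invariance principle is due to Telcs \cite{Te}, and its quenched form, for almost every tiling, to Bartha and Telcs \cite{BT}. To our knowledge the following statement was not known for any non-periodic repetitive configuration.

\begin{thm}\label{thm:main}
Let $\OO$ be a linearly repetitive configuration with finite horizon. There is a positive definite matrix $\Sigma$ such that, for every initial distribution that is absolutely continuous with respect to the Liouville measure, the processes
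\[
\bigl(N^{-1/2}q(Nt)\bigr)_{t\ge0}
\]
converge weakly as $N\to\infty$ to a centered Brownian motion with covariance $\Sigma$. If the collection of patches of $\OO$ is invariant under a rotation by an angle outside $\pi\Z$, then $\Sigma$ is scalar.
\end{thm}

Decorate the two marked rhombi of a Penrose tiling with scatterers so that the horizon is finite. The resulting configuration is linearly repetitive and its collection of patches has fivefold symmetry. Theorem \ref{thm:main} therefore proves Sz\'asz's conjecture, for every Penrose tiling.

The method comes from discrepancy theory. Lagarias and Pleasants \cite{LP} noticed that in a linearly repetitive set every box contains a copy of the lightest box of a comparable smaller size. The gap between the largest and smallest averages of a weight thus shrinks by a fixed factor from one scale to the next. Smilansky and Solomon \cite{SS} showed that this argument tolerates inexact copies, and summed the resulting power saving over all scales to straighten the set by a biLipschitz map. We use the same mechanism to build coordinates that straighten the motion. Each round of our construction costs a fixed factor in scale and reduces the error by a fixed factor. The operator involved is only approximately determined by patches, and the mismatch is absorbed in the error.

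The outcome is Theorem \ref{thm:hom}, a polynomial rate of homogenization for non-symmetric elliptic operators on linearly repetitive sets. Such rates are known under mixing or almost periodicity assumptions \cite{AS,SZ}, and we assume neither. In the plane a polynomial rate beats the logarithm in the Sobolev inequality. This gives pointwise estimates, which allow the particle to start anywhere.

The second ingredient is Theorem \ref{thm:red}, which attaches such an operator to the billiard. Averaging over stable manifolds gives a Markov operator that preserves the collision measure, and hence a non-negative energy. The Lasota--Yorke inequality of Demers and Zhang, together with a Hopf argument, shows that this energy controls everything except the label of the scatterer. An invariant measure is exploited in a similar spirit for persistent random walks in \cite{To}, and anisotropic spaces are combined with conditional expectations in \cite{DMN}. This reduction does not use repetitivity, which leads to our second result.

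\begin{thm}\label{thm:random}
Let $\OO$ be a random configuration whose law is invariant and ergodic under translations by $\Z^2$, and which almost surely has FLC and finite horizon. Then there is a non-random positive definite $\Sigma$ such that the convergence in Theorem \ref{thm:main} holds for almost every realization of $\OO$.
\end{thm}

For example, one may choose one of finitely many patterns independently in each unit square, provided that the horizon stays finite. No smallness of the disorder is needed.

\begin{remark}
We do not treat infinite horizon or higher dimensions, and our proofs use FLC. In view of \cite{SS} it is natural to ask the following.
\end{remark}

\begin{ques}
Does Theorem \ref{thm:main} hold for almost linearly repetitive configurations?
\end{ques}

\section{Lagarias--Pleasants for local functions, and homogenization}\label{sec:hom}

Throughout, $c$ and $C$ are positive constants that may change from line to line, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$ or $\ell^2$. In this section $\OO$ is linearly repetitive.

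Let $r\ge2$. A function or vector field $F$ on $\R^2$ is \emph{$r$-local} if $F(x+\cdot)=F(y+\cdot)$ on $B_1$ whenever the $r$-patches at $x$ and $y$ are equal. An operator $A$ on vector fields is \emph{$r$-local} if $AF(x+\cdot)=AG(y+\cdot)$ on $B_1$ whenever these patches are equal and $F(x+\cdot)=G(y+\cdot)$ on $B_r$. Such an operator maps $s$-local fields to $(r+s)$-local fields. A sequence $(\gamma_i)$ is \emph{local} if $\gamma_i$ depends only on a patch of fixed radius at $x_i$.

Fix local weights $m_i>0$. The \emph{weighted mean} of $\gamma$ is the limit of $\sum m_i\gamma_i/\sum m_i$ over large squares. Fix also a large $R_0$. An \emph{edge} is a pair $e=(i,j)$ with $0<|x_i-x_j|\le R_0$, and we put $x_e=x_i$ and $dw(e)=w_j-w_i$. As $R_0$ is large, any two centroids are joined by a path of at most $C|x_i-x_j|$ edges.

\begin{definition}\label{def:ell}
A bounded operator $H$ on $\ell^2$ is \emph{elliptic} if its form $\mathfrak a(w,w')=\sum_i m_i(Hw)_iw'_i$ can be written as $\sum_{e,e'}a(e,e')\,dw(e')\,dw'(e)$, and the following hold.
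\begin{itemize}
\item[(a)] (\emph{decay}) $|a(e,e')|\le C\exp(-c|x_e-x_{e'}|)$.
\item[(b)] (\emph{approximate invariance}) If $r\ge4R_0$, the $r$-patches at $x_e$ and $x_e+z$ are equal, and $|x_e-x_{e'}|\le r/2$, then $|a(e,e')-a(e+z,e'+z)|\le C\exp(-cr)$.
\item[(c)] (\emph{coercivity}) $\mathfrak a(w,w)\ge c\|dw\|^2$ for all $w\in\ell^2$.
\end{itemize}
\end{definition}

The graph Laplacian of a Penrose tiling is an example.

\begin{thm}\label{thm:hom}
Let $H$ be elliptic. There exist $0<\kappa<1$ and a positive definite matrix $\Sigma_0$ with the following property, where $\GG=\frac12\Div(\Sigma_0\nabla)$. Let $f,g\in C_c^\infty(\R^2)$, and let $\gamma$ be local with weighted mean zero. For $0<\eps<1/2$, the solution $w\in\ell^2$ of
\begin{equation}\label{eq:res}
\eps^2w_i+(Hw)_i=\eps^2(f-\GG f)(\eps x_i)+\eps^2\gamma_i\,g(\eps x_i)
\end{equation}
satisfies $\sup_i|w_i-f(\eps x_i)|\le C\eps^\kappa$. The constant $C$ is unchanged when $f$ and $g$ are translated.
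\end{thm}

The solution exists by the Lax--Milgram lemma. The proof of the estimate rests on the following version of \cite[Theorem 5.1]{LP} and \cite[\S2]{SS}. We include the argument because we need constants that do not depend on $r$.

\begin{lem}\label{lem:LP}
Every local $F\in L^1_{\rm loc}$ has a mean $\mean F$, the limit of its averages over large squares. Put $\|F\|_*=\mean{|F|^2}^{1/2}$. There are $C$ and $0<\delta_0<1$, depending only on $C_{\rm rep}$, such that for every $r$-local $F\in L^2_{\rm loc}$ and every square $Q$ of side $L\ge r$,
\[
\frac1{|Q|}\int_Q|F|^2\le C\|F\|_*^2,\qquad
\Bigl|\frac1{|Q|}\int_QF-\mean F\Bigr|\le C\Bigl(\frac rL\Bigr)^{\delta_0}\|F\|_*.
\]
\end{lem}

\begin{proof}
We may take $F$ real. For $t\ge r$, let $F^+(t)$ and $F^-(t)$ be the supremum and infimum of the averages of $F$ over boxes with both sides in $[t,2t]$. On such a box $F$ is determined by the $3t$-patch at the center, so these numbers are finite. Every box with sides at least $t$ splits into such boxes, so its average lies between them.

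Put $K=6C_{\rm rep}+4$. Each box with sides in $[Kt,2Kt]$ contains a translate of any prescribed small box, carrying the same values of $F$, at distance at least $t$ from its boundary. The translate fills a fraction at least $c=(2K)^{-2}$, and the remainder splits into boxes with sides at least $t$. Hence
\[
F^+(Kt)\le(1-c)F^+(t)+cF^-(t),\qquad F^-(Kt)\ge(1-c)F^-(t)+cF^+(t).
\]
So $F^+-F^-$ contracts by a fixed factor at each step. The mean exists, and the average over $Q$ differs from it by at most $C(r/L)^{\delta_0}(F^+(r)-F^-(r))$. The second inequality, applied to $|F|^2$, gives $\|F\|_*^2\ge c\,(|F|^2)^+(r)$. This proves the first assertion and bounds $|F^\pm(r)|$ by $C\|F\|_*$.
\end{proof}

If $A$ is local and bounded on $L^2$, then $\|AF\|_*\le\|A\|\,\|F\|_*$ for local $F$, as one sees by restricting $F$ to a large square.

Fix a smooth radial probability density $\omega$ supported in $B_1$, with $\hat\omega\ge0$, and put $\omega_L=L^{-2}\omega(\cdot/L)$. Let $G_L$ be the radial function supported in $B_L$ whose Laplacian is the unit mass at $0$ minus $\omega_L$. Then $\|\nabla G_L\|_{L^1}\le CL$. Approximating $\omega_L$ by constants on squares of side $\sqrt{rL}$, we get from Lemma \ref{lem:LP} that
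\begin{equation}\label{eq:moll}
\sup|\omega_L*F-\mean F|\le C(r/L)^{\delta_0/2}\|F\|_*\qquad\text{for $r$-local $F$ and } L\ge r.
\end{equation}
We write $\nabla^\perp=(-\partial_2,\partial_1)$.

\begin{lem}\label{lem:helm}
For every $\eta>0$ there is $K\ge2$ such that every $r$-local field $F\in L^2_{\rm loc}$ can be written as
\[
F=\mean F+\nabla\psi+\nabla^\perp\sigma+F',
\]
where $\psi,\sigma\in H^1_{\rm loc}$ and $F'$ are $Kr$-local, and
\[
\|\nabla\psi\|_*\le\|F\|_*,\qquad \|F'\|_*\le\eta\|F\|_*,\qquad \|\psi\|_*+\|\sigma\|_*\le CKr\|F\|_*.
\]
\end{lem}

\begin{proof}
Let $L=(K-1)r$ and $V=G_L*F$. Then
\[
F-\omega_L*F=\Delta V=\nabla\Div V+\nabla^\perp\operatorname{curl}V.
\]
Take $\psi=\Div V$, $\sigma=\operatorname{curl}V$ and $F'=\omega_L*F-\mean F$. The local operator $F\mapsto\nabla\psi$ has the Fourier multiplier $(1-\hat\omega(L\xi))\,\xi\xi^T/|\xi|^2$, of norm at most one. The other two bounds follow from \eqref{eq:moll} and $\|\nabla G_L\|_{L^1}\le CL$.
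\end{proof}

To use this lemma we transfer $H$ to the plane. Let $D_i$ be discs of a fixed small radius about the $x_i$. Choose a smooth partition of unity $(\chi_i)$ such that $\chi_i=1$ on $D_i$, $\chi_i$ is supported within distance $R_0/2$ of $x_i$, and $\chi_i(x_i+\cdot)$ depends only on a patch of fixed radius at $x_i$. Let $(Sv)_i$ be the average of $v$ over $D_i$, and let $Jw=\sum w_i\chi_i$, so that $SJw=w$. Then
\[
dSv(i,j)=\frac1{|D_i|}\int_{D_i}\int_0^1(x_j-x_i)\cdot\nabla v\bigl(y+t(x_j-x_i)\bigr)\,dt\,dy,\qquad
\nabla Jw=\sum_{(i,j)}\chi_i\nabla\chi_j\,dw(i,j).
\]
These formulas make sense with $\nabla v$ and $dw$ replaced by arbitrary fields and edge functions. They therefore define a bounded operator $A$ on $L^2(\R^2;\R^2)$ with
\begin{equation}\label{eq:A}
(A\nabla v,\nabla z)=\mathfrak a(Sv,Sz)+\bigl(\nabla(v-JSv),\nabla(z-JSz)\bigr).
\end{equation}
It is the identity plus an integral operator with kernel $O(e^{-c|x-y|})$. By (c), $(A\nabla v,\nabla v)\ge c_0\|\nabla v\|^2$ for some $c_0>0$ and all $v\in H^1$.

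For large $r$, choose one occurrence of each $(r/2)$-patch at a centroid. Replace $a(e,e')$ by its value at the chosen occurrence of the patch at $x_e$ if $|x_e-x_{e'}|\le r/4$, and by zero otherwise. By (a) and (b) this produces an $r$-local operator $A_r$ with $\|A-A_r\|\le C/r$. Cutting off a local function $\psi$ outside a large square gives $\mean{\nabla\psi\cdot A_r\nabla\psi}\ge\frac12c_0\|\nabla\psi\|_*^2$ for large $r$. Hence there are $\lambda>0$ and $\theta<1$ such that
\begin{equation}\label{eq:contr}
\|\nabla\psi-\lambda A_r\nabla\psi\|_*\le\theta\|\nabla\psi\|_*
\end{equation}
for all large $r$ and all local $\psi\in H^1_{\rm loc}$. The next lemma is a localized form of a classical fixed point scheme for correctors, see \cite{MoS}.

\begin{lem}\label{lem:corr}
There are a matrix $A^0$, $\delta>0$ and a geometric sequence $r_k\to\infty$ with the following property. For $r=r_k$ and $j=1,2$ there are $r$-local $\varphi_j,\sigma_j\in H^1_{\rm loc}$ and a $2r$-local field $F_j$ such that
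\[
A_r(\ee_j+\nabla\varphi_j)=A^0\ee_j+\nabla^\perp\sigma_j+F_j,
\]
\[
\|F_j\|_*\le Cr^{-\delta},\qquad\|\nabla\varphi_j\|_*\le C,\qquad\|\varphi_j\|_*+\|\sigma_j\|_*\le Cr.
\]
\end{lem}

\begin{proof}
Fix $\ee=\ee_j$ and $\eta$ with $\theta_1=\theta+\eta<1$. Take $K$ from Lemma \ref{lem:helm}, and let $r_k=(2K)^kr_0$ with $r_0$ large. We construct constant vectors $b^k$, $r_k$-local functions $\varphi^k,\sigma^k$ and $2r_k$-local fields $F^k$ with
\[
A_{r_k}(\ee+\nabla\varphi^k)=b^k+\nabla^\perp\sigma^k+F^k.
\]
Start with $F^0=A_{r_0}\ee$ and the other terms zero. Given step $k$, decompose $F^k=\mean{F^k}+\nabla\psi+\nabla^\perp\sigma+F'$ by Lemma \ref{lem:helm}. Set $\varphi^{k+1}=\varphi^k-\lambda\psi$, $\sigma^{k+1}=\sigma^k+\sigma$, $b^{k+1}=b^k+\mean{F^k}$, and
\[
F^{k+1}=(\nabla\psi-\lambda A_{r_{k+1}}\nabla\psi)+F'+(A_{r_{k+1}}-A_{r_k})(\ee+\nabla\varphi^k).
\]
The required identity and locality are preserved.

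Put $t_k=\|F^k\|_*$ and $g_k=\|\ee+\nabla\varphi^k\|_*$. By \eqref{eq:contr},
\[
t_{k+1}\le\theta_1t_k+Cg_k/r_k,\qquad g_{k+1}\le g_k+\lambda t_k.
\]
The quantity $g_k+\lambda t_k/(1-\theta_1)$ grows by a factor of at most $1+C/r_k$ at step $k$, so it is bounded. Hence $t_k\le Cr_k^{-\delta}$ for some $\delta>0$. The vectors $b^k$ converge at the same rate to a limit $A^0\ee$, and we absorb $b^k-A^0\ee$ in $F^k$. The last bound follows by summing a geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hom}]
Write $f_\eps(x)=f(\eps x)$, and put
\[
m=\sum m_i|D_i|^{-1}1_{D_i},\qquad m^\gamma=\sum m_i\gamma_i|D_i|^{-1}1_{D_i},\qquad\Sigma_0=\frac{A^0+(A^0)^T}{\mean m}.
\]
Thus $\mean m\,\GG=\Div A^0\nabla$ and $\mean{m^\gamma}=0$. Define
\[
b(v,z)=(A\nabla v,\nabla z)+\eps^2\int mvz,\qquad\|z\|_\eps^2=\|\nabla z\|^2+\eps^2\|z\|^2.
\]
The Poincar\'e inequality gives $b(z,z)\ge c\|z\|_\eps^2$. By \eqref{eq:res} and \eqref{eq:A}, the function $v=Jw$ satisfies
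\begin{equation}\label{eq:v}
b(v,z)=\eps^2\int\bigl(m\,(f-\GG f)_\eps+m^\gamma g_\eps\bigr)z+O(\eps)\|z\|_\eps\qquad(z\in H^1).
\end{equation}

Choose $r=r_k$ comparable to $\eps^{-1/4}$, and let $v_\eps=f_\eps+\sum_j\varphi_j\,\partial_j(f_\eps)$. By Lemma \ref{lem:LP},
\begin{equation}\label{eq:prod}
\|F\,h_\eps\|\le C_h\,\eps^{-1}\|F\|_*\qquad\text{for $2r$-local $F$ and }h\in C_c^\infty.
\end{equation}
Hence $\nabla v_\eps=\sum_j\partial_j(f_\eps)(\ee_j+\nabla\varphi_j)+O(\eps r)$ in $L^2$, and $\|\nabla v_\eps\|\le C$. Replacing $A$ by $A_r$ costs $O(1/r)$. Commuting $A_r$ with multiplication by $\partial_j(f_\eps)$ costs $O(\eps r)$, because this factor oscillates by $O(\eps^2r)$ on each square of side $r$. Lemma \ref{lem:corr} now yields, in $L^2$,
\begin{equation}\label{eq:flux}
A\nabla v_\eps=A^0\nabla f_\eps+\nabla^\perp\Bigl(\sum_j\sigma_j\,\partial_j(f_\eps)\Bigr)+O(r^{-\delta}+\eps r),
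\end{equation}
where we take $\delta\le\delta_0/2$. The middle term is orthogonal to gradients. Subtracting from \eqref{eq:v}, we get
\[
b(v-v_\eps,z)=\eps^2\int\bigl((\mean m-m)(\GG f)_\eps+m^\gamma g_\eps\bigr)z+O(r^{-\delta}+\eps r)\|z\|_\eps.
\]
Both $\mean m-m$ and $m^\gamma$ are bounded local functions of mean zero. Any such function $F$ equals $\omega_r*F+\Div(\nabla G_r*F)$, where the first term is $O(r^{-\delta})$ by \eqref{eq:moll} and the field in the second is $O(r)$. After an integration by parts, the integral term is therefore also $O(r^{-\delta}+\eps r)\|z\|_\eps$. Taking $z=v-v_\eps$ gives
\begin{equation}\label{eq:energy}
\|v-v_\eps\|_\eps\le C(r^{-\delta}+\eps r).
\end{equation}

By Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
|(Sz)_i|^2\le C\|z\|_\eps^2\int\frac{|\widehat{1_{D_i}}(\xi)|^2}{\eps^2+|\xi|^2}\,d\xi\le C\log(1/\eps)\,\|z\|_\eps^2.
\]
Also $\|\varphi_j\|_{L^2(D_i)}\le Cr^2$ by Lemma \ref{lem:LP}, so $|(Sv_\eps)_i-f(\eps x_i)|\le C\eps r^2$. Since $w=Sv$, the estimate follows for any $\kappa<\delta/4$. No constant depends on the location of the supports of $f$ and $g$.

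Finally, \eqref{eq:flux} and an integration by parts show that $(A\nabla v_\eps,\nabla v_\eps)\to(A^0\nabla f,\nabla f)$ and $(\nabla v_\eps,\nabla f_\eps)\to\|\nabla f\|^2$. Hence $(A^0\nabla f,\nabla f)\ge c_0\|\nabla f\|^2$ for all $f\in C_c^\infty$, and $\Sigma_0$ is positive definite.
\end{proof}

\section{From the billiard to an elliptic operator}\label{sec:red}

In this section $\OO$ is any configuration with FLC and finite horizon. The collision space is $M=\bigsqcup M_i$, where $M_i=\partial O_i\times[-\pi/2,\pi/2]$ has coordinates $(s,\vartheta)$, and $\iota(x)=i$ for $x\in M_i$. The collision map $T$ preserves $d\mu=\cos\vartheta\,ds\,d\vartheta$. We set $m_i=\mu(M_i)$, and take $R_0$ so large that consecutive collisions occur at the two ends of an edge. A sequence $w$ is identified with the function $w\circ\iota$.

The lines $|\vartheta|=\pi/2-k^{-2}$, $k\ge k_0$, cut $M$ into \emph{homogeneity strips}. Let $W(x)$ be the homogeneous stable manifold of $x$, that is, the maximal stable manifold through $x$ whose forward images never cross these lines. Its length is $|W(x)|$, and $r(x)$ is the distance from $x$ to its nearer end. We use two groups of known results, in which $\theta<1$ is a constant.

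\begin{prop}[{\cite[Chapters 4--7]{CM}, \cite{L1,L2}}]\label{prop:classical}\leavevmode
\begin{itemize}
\item[(a)] The curves $W(x)$ form a measurable partition, and $TW(x)\subset W(Tx)$. They are decreasing graphs over $s$, with bounded curvature and with slopes bounded away from $0$ and $\infty$. The map $T^n$ shortens arcs of stable manifolds by a factor of at most $C\theta^n$. The conditional measure of $\mu$ on $W$ has a density $\rho_W$ with respect to arclength, and $\log\rho_W$ is uniformly $\frac13$-H\"older.
\item[(b)] $\mu\{x\in M_i:r(x)<t\}\le Ct$, and $\int_{M_i}|W(x)|^{-1}d\mu\le C$.
\item[(c)] (\emph{growth lemma}) $\int_W|W(T^{-n}x)|^{-1}\rho_W\le C(\theta^n|W|^{-1}+1)$.
\item[(d)] The singularities of $T^n$ are decreasing curves. Each continues in both directions, as a decreasing curve in the singular set, to the boundary of $M$. An increasing or vertical curve on which $T^n$ is smooth has length at most $C\theta^n$.
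\item[(e)] (\emph{local ergodicity}) A measurable function that, off a null set, is constant on all local stable and all local unstable manifolds is almost everywhere constant on each $M_i$.
\end{itemize}
\end{prop}

\begin{prop}[\cite{DZ1,DZ2}, normalized as in \cite{DPZ}]\label{prop:DZ}
There are $0<p<\frac13$, $\beta>0$ and a class $\WW$ of decreasing curves, each inside one homogeneity strip, with the following properties. The class contains all short arcs of the curves $W(x)$, and is closed under taking subarcs and under vertical translation within a strip. Let $\BB_i^w$ be the completion of $C^1(M_i)$ in the norm
\[
|h|_i=\sup\Bigl\{\Bigl|\int_Vh\psi\Bigr|\;:\;V\in\WW,\ V\subset M_i,\ \|\psi\|_{C^p(V)}\le1\Bigr\}.
\]
There is a Banach space $\BB_i\supset C^1(M_i)$ that embeds compactly in $\BB_i^w$, such that:
\begin{itemize}
\item[(a)] If $V,V'\in\WW$ lie in the same strip and are graphs over the same interval, at $C^1$-distance $t$, and $\psi=\psi(s)$ has $C^p$-norm at most one, then $|\int_Vh\psi-\int_{V'}h\psi|\le Ct^\beta\|h\|_{\BB_i}$.
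\item[(b)] The operator $\LL h=h\circ T^{-1}$ extends to both families of spaces, and
\[
|\LL^nh|_i\le C\max_j|h|_j,\qquad\|\LL^nh\|_{\BB_i}\le C\theta^n\max_j\|h\|_{\BB_j}+C\max_j|h|_j,
\]
where the maxima are over $|x_j-x_i|\le Cn$.
\end{itemize}
\end{prop}

Part (e) is proved for infinite tables by Lenci. The other statements are usually formulated for billiards on a torus. They concern the iterates of one curve or of two neighboring curves, and their constants depend only on bounds for the curvature of the scatterers, its derivatives, and the length of free flights. These bounds hold uniformly on $\OO$, so the statements apply to it. The range of the maxima in (b) reflects that $n$ collisions move the particle by at most $Cn$.

For $h=(h_i)$ with $h_i\in\BB_i^w$, put $\bar h(W)=\int_Wh\rho_W$. We regard $\bar h$ also as a function on $M$. Since $|\bar h(W)|\le C|h|_i/|W|$, the map $h\mapsto\bar h$ is continuous from $\BB_i^w$ to $L^1(M_i)$. Let $\Pi h$ be the sequence of $\mu$-averages of $\bar h$ over the $M_i$. For a function $u$ of the curves $W$, define
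\[
Pu(W)=\int_Wu(T^{-1}x)\,\rho_W.
\]
This is a Markov operator, and $\overline{\LL h}=P\bar h$. It is a contraction of $L^2(\mu)$, and
\begin{equation}\label{eq:dir}
(u,u-Pu)=\tfrac12\|u-u\circ T\|^2,\qquad\|u-Pu\|\le\|u-u\circ T\|.
\end{equation}
The second relation holds because $P(u\circ T)=u$.

\begin{thm}\label{thm:red}
There is an elliptic operator $H$, with weights $m_i=\mu(M_i)$, such that for every $w\in\ell^2$ there is a function $u$ of the curves $W$ satisfying
\[
u-Pu=Hw,\qquad|u(W)-w_{\iota(W)}|\le C\,|W|^{-1/4}\sup|dw|.
\]
\end{thm}

We first strengthen the norm so that $\bar h$ is square integrable. Let $\XX_i\subset\BB_i$ be the Banach space with norm
\[
\|h\|_i=\|h\|_{\BB_i}+\sup_{W\subset M_i}|W|^{1/4}|\bar h(W)|,
\]
and let $\XX$ be the $\ell^2$-sum of the $\XX_i$. By Proposition \ref{prop:classical}(b), $\|\bar h\|\le C\|h\|_\XX$. Moreover,
\begin{equation}\label{eq:LY}
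\|\LL^nh\|_i\le C\theta^{n/4}\max_j\|h\|_j+C_n\max_j|h|_j,
\end{equation}
with maxima as before. To see this we must bound $|W|^{1/4}|P^n\bar h(W)|$. The components of $T^{-n}W$ longer than $\theta^n$ contribute at most $C\theta^{-n}\max|h|_j$. The shorter ones contribute at most $\max\|h\|_j$ times
\[
|W|^{1/4}\,P^n\bigl(|\cdot|^{-1/4}1_{|\cdot|\le\theta^n}\bigr)(W)\le|W|^{1/4}\min\bigl(\theta^{3n/4}Z,\,Z^{1/4}\bigr),\qquad Z=P^n\bigl(|\cdot|^{-1}\bigr)(W).
\]
By the growth lemma this is $O(\theta^{n/4})$. Use the first bound if $|W|\ge\theta^n$ and the second otherwise.

The main step is the following Liouville property.

\begin{lem}\label{lem:liou}
Let $h^k$ have components in the spaces $\XX_j$, let $u^k=\overline{h^k}$ and $t_k\in[0,1]$, and let $i_k$ be indices with $(\Pi h^k)_{i_k}=0$. Put $d_j=1+|x_j-x_{i_k}|$. Suppose that, uniformly in $j$,
\[
\|h^k\|_j\le Cd_j^3,\qquad\|h^k-t_k\LL h^k\|_j+\|u^k-u^k\circ T\|_{L^2(M_j)}\le o(1)\,d_j^3.
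\]
Then $\max_{d_j\le R}\|h^k\|_j\to0$ for every $R$.
\end{lem}

\begin{proof}
Since $h^k-t_k^n\LL^nh^k\to0$ locally for each $n$, it is enough by \eqref{eq:LY} to prove the claim for the weak norms. Translate $x_{i_k}$ to the origin. By FLC and compactness, along a subsequence the configurations converge to one with the same geometric bounds, $t_k\to t$, and $h^k\to h$ in every $\BB_j^w$. We have $h=t\LL h$, and $u=\bar h$ satisfies $u\circ T=u$. Also $|h|_j\le Cd_j^3$, and Proposition \ref{prop:DZ}(a) holds for $h$ with $Cd_j^3$ in place of the strong norm. We must show that $h=0$. If $t<1$, then $|h|_j=t^n|\LL^nh|_j\le Ct^n(d_j+n)^3\to0$. So assume $t=1$.

\emph{Step 1. For almost every $W$, every subarc $V\subset W$ and every $\psi\in C^p(V)$,}
\begin{equation}\label{eq:step1}
\int_Vh\,\psi\rho_W=u(W)\int_V\psi\rho_W.
\end{equation}
Let $W_l$ be the homogeneous components of $T^{-n}W$, and let $p_l$ be the conditional measure of $T^nW_l$ in $W$. For almost every $W$ we have $u(W_l)=u(W)$ for all $n$ and $l$. Since $h=\LL^nh$, the left side of \eqref{eq:step1} equals
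\[
\sum_lp_l\int_{W_l\cap T^{-n}V}h\,(\psi\circ T^n)\,\rho_{W_l}.
\]
At most two of the $W_l$ are cut by the ends of $T^{-n}V$. Since $p_l/|W_l|\le C\theta^n/|W|$, they contribute $O(n^3\theta^n)$. On the others, $\psi\circ T^n$ differs from its $\rho_{W_l}$-average by $O(\theta^{pn})$ in $C^p$. Replacing it by this average costs $O(n^3\theta^{pn})\sum_lp_l/|W_l|$, and the sum is bounded by the growth lemma. What remains is $u(W)\int_V\psi\rho_W+o(1)$.

\emph{Step 2. The function $u$ is constant.} The first $n$ collisions occur on $O(n^2)$ possible scatterers. By Proposition \ref{prop:classical}(b) and the Borel--Cantelli lemma, almost every $x$ has $r(T^{\pm n}x)\ge n^{-4}$ for all large $n$. Two typical points of a local stable manifold are thus eventually mapped into the same curve $W$, so $u$ takes the same value at both.

Now let $x,y$ be typical points of a local unstable manifold, and let $U$ be the arc between them. The increasing arc $T^{-n}U$ has length $O(\theta^n)$. For large $n$, the curves $W(T^{-n}x)$ and $W(T^{-n}y)$ therefore lie in one strip, and contain graphs $V,V'$ over a common interval of length $cn^{-4}$ centered at the $s$-coordinate of $T^{-n}x$. The map $T^n$ is smooth on $V$, $V'$ and $T^{-n}U$. It is also smooth on every vertical segment from $V$ to $V'$. Indeed, a singularity curve meeting such a segment could cross neither $V$ nor $V'$, so its continuation would meet $T^{-n}U$. By Proposition \ref{prop:classical}(d), $V$ and $V'$ are $O(\theta^n)$-close. Their curvatures are bounded, so they are $O(\theta^{n/2})$-close in $C^1$. Step 1 and Proposition \ref{prop:DZ}(a) give
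\[
\bigl|u(x)|V|-u(y)|V'|\bigr|\le Cn^3\theta^{\beta n/2}.
\]
Since $|V|\ge cn^{-4}$ and $|V'|/|V|\to1$, we conclude that $u(x)=u(y)$.

By local ergodicity $u$ is constant on each $M_i$. By invariance, the constants agree for scatterers joined by a non-tangential free flight. A generic line through two given scatterers provides a chain of such flights between them. So $u$ is constant, and it is zero because $\Pi h$ vanishes at the origin.

\emph{Step 3. $h=0$.} Let $V\in\WW$. After cutting $V$ in two, we may assume that its small vertical translates $V_y$ in one direction stay in its strip. Let $\psi=\psi(s)$ be in $C^p$ and let $\eta$ be a smooth function of $y$ supported in this range. Then $\int\eta(y)\int_{V_y}h\psi\,dy$ is the integral of $h$ over $M$ against a function that is piecewise $C^p$ on each curve $W$. Disintegrating along these curves, which is legitimate by density and Proposition \ref{prop:classical}(b), we see from \eqref{eq:step1} that it vanishes. The function $y\mapsto\int_{V_y}h\psi$ is continuous by Proposition \ref{prop:DZ}(a). Hence $\int_Vh\psi=0$.
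\end{proof}

To pass from $\ell^2$ bounds to the pointwise hypotheses of this lemma we use a simple selection rule. If $a,b$ are non-negative sequences with $\|a\|=1$ and $\|b\|\le C$, then for some $i$
\begin{equation}\label{eq:select}
a_i>0\quad\text{and}\quad b_j\le C'a_i(1+|x_i-x_j|)^2\ \text{ for all }j,
\end{equation}
where $C'$ depends only on $C$ and $\OO$. This holds because the sequence $b_i^*=\sup_jb_j(1+|x_i-x_j|)^{-2}$ satisfies $\|b^*\|\le C''\|b\|$.

\begin{lem}\label{lem:inv}
The operator $\KK=(I-\Pi)(I-\LL)$ is invertible on $\ker\Pi\subset\XX$. The $(i,j)$ block of $\KK^{-1}$ has norm $O(e^{-c|x_i-x_j|})$. If the $r$-patches at $x_i$ and $x_i+z$ are equal and $|x_i-x_j|\le3r/4$, this block differs from its translate by $z$ by $O(e^{-cr})$.
\end{lem}

\begin{proof}
Let $\KK_t=I-t(I-\Pi)\LL$ on $\ker\Pi$, so that $\KK_0=I$ and $\KK_1=\KK$. By the method of continuity, invertibility follows once $\|\KK_th\|_\XX\ge c\|h\|_\XX$ for all $t\in[0,1]$.

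If this fails, there are $t_k$, necessarily bounded away from $0$, and unit vectors $h^k$ with $\KK_{t_k}h^k\to0$. For $h\in\ker\Pi$ and $u=\bar h$, \eqref{eq:dir} gives
\[
\bigl(u,\overline{\KK_th}\bigr)=(1-t)\|u\|^2+\tfrac t2\|u-u\circ T\|^2.
\]
Hence $\|u^k-u^k\circ T\|\to0$. By \eqref{eq:dir} again, $\Pi\LL h^k=\Pi(Pu^k-u^k)\to0$, and so $h^k-t_k\LL h^k\to0$ in $\XX$. Thus the sequence
\[
\epsilon_j=\|h^k-t_k\LL h^k\|_j+\|u^k-u^k\circ T\|_{L^2(M_j)}
\]
tends to zero in $\ell^2$. Apply \eqref{eq:select} to $a_j=\|h^k\|_j$ and $b_j=a_j+\epsilon_j/\|\epsilon\|$, reading $0/0$ as $0$, and call the resulting index $i_k$. Then $h^k/a_{i_k}$ satisfies the hypotheses of Lemma \ref{lem:liou} and has norm one at $i_k$, a contradiction.

Decay follows by the argument of Combes and Thomas \cite{CT}. The operator $\KK$ has finite range. Conjugating it by multiplication with $e^{c\psi(x_i)}$, where $\psi$ is bounded and $1$-Lipschitz, changes it by $O(c)$ in norm. For small $c$ the conjugates thus have uniformly bounded inverses.

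For the last claim, let $g$ be a unit vector supported at $j$. Truncate $\KK^{-1}g$ to the disc of radius $r-C$ about $x_i$, and translate it by $z$. The result solves the translated equation up to an error $O(e^{-cr})$, and we apply $\KK^{-1}$ to this error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
For an edge $e=(i,j)$, put $h_e=\KK^{-1}(I-\Pi)(1_{M_i}\LL1_{M_j})$ and $M_e=M_i\cap T^{-1}M_j$. Given $w\in\ell^2$, let
\[
h'=\sum_edw(e)\,h_e,\qquad h=w+h',\qquad u=\bar h.
\]
Since $w-\LL w=-\sum_{(i,j)}dw(i,j)\,1_{M_i}\LL1_{M_j}$, we have $(I-\Pi)(h-\LL h)=0$. So $h-\LL h$ is a sequence, and we define $Hw$ to be this sequence. Then $u-Pu=Hw$. Lemma \ref{lem:inv} gives $\|h'\|_\XX\le C\|dw\|$ and $\|h'\|_i\le C\sup|dw|$, and the latter is the stated bound on $u-w$.

It remains to show that $H$ is elliptic. We have
\[
\mathfrak a(w,w')=\int u\,(w'-w'\circ T)\,d\mu=-\sum_edw'(e)\int_{M_e}u\,d\mu.
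\]
By time reversal, $\mu(M_{(i,j)})=\mu(M_{(j,i)})$. Substituting $u=w+\overline{h'}$, we obtain the form required in Definition \ref{def:ell}, with
\[
a(e,e')=\tfrac12\mu(M_e)\,1_{e=e'}-\int_{M_e}\overline{h_{e'}}\,d\mu.
\]
Properties (a) and (b) follow from Lemma \ref{lem:inv}.

Since $\Pi u=w$, \eqref{eq:dir} shows that $\mathfrak a(w,w)=(u,u-Pu)=\frac12\|u-u\circ T\|^2$. Suppose that (c) fails. Then there are $w^k$ with $\|dw^k\|=1$ and $\|u^k-u^k\circ T\|\to0$, and \eqref{eq:dir} gives $h^k-\LL h^k=Hw^k\to0$ in $\XX$. Let $a_j$ be the $\ell^2$-norm of $dw^k$ on the edges leaving $j$. Define $\epsilon_j$ as in the previous proof with $t_k=1$, and apply \eqref{eq:select} with $b_j=a_j+\|h^k-w^k\|_j+\epsilon_j/\|\epsilon\|$. Summing $dw^k$ along paths, we see that $(h^k-w^k_{i_k})/a_{i_k}$ satisfies the hypotheses of Lemma \ref{lem:liou}. Its image under $\Pi$ therefore tends to zero near $i_k$. This contradicts the definition of $a_{i_k}$.
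\end{proof}

\section{Linearly repetitive Lorentz gases are diffusive}\label{sec:ip}

Let $H$ be the operator of Theorem \ref{thm:red}. Repetitivity enters the proof of convergence only through the existence of means and the following consequence of Theorem \ref{thm:hom}: for some $\kappa>0$, the solutions of \eqref{eq:res} satisfy
\begin{equation}\label{eq:input}
\sup_i|w_i-f(\eps x_i)|\to0,\qquad\sup|dw|\le C\eps^\kappa.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The involution $(s,\vartheta)\mapsto(s,-\vartheta)$ preserves $\mu$ and conjugates $T$ to $T^{-1}$. It is therefore enough to study backward orbits $T^{-n}x$, where $x$ has a law $\nu\ll\mu$. Let $X_n=W(T^{-n}x)$, let $\iota_n=\iota(X_n)$, and let $\FF_n$ be the $\sigma$-algebra generated by $X_n$. These $\sigma$-algebras increase and generate all measurable sets, since $|T^nX_n|\le C\theta^n$. Approximating $\nu$ in total variation and discarding finitely many collisions, we may assume that its density is bounded, $\FF_0$-measurable and supported on finitely many $M_i$. Then $(X_n)$ is a Markov chain with transition operator $P$, and $\sup_n\E|X_n|^{-1}<\infty$ by Proposition \ref{prop:classical}(b),(c).

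\emph{Step 1. Collision time.} Let $w$ solve \eqref{eq:res}, and take $u$ from Theorem \ref{thm:red}. Then $u(X_n)+\sum_{k<n}(Hw)_{\iota_k}$ is a martingale. In the identity
\[
u-w=P^n(u-w)+(P^nw-w)+\sum_{k<n}P^kHw,
\]
the first term is at most $C\eps^\kappa(P^n|\cdot|^{-1})^{1/4}$ and the others are $O(n\eps^\kappa)$. Taking $n$ comparable to $1+\bigl|\log|W|\bigr|$, we get
\[
|u(W)-w_{\iota(W)}|\le C\eps^\kappa\bigl(1+\bigl|\log|W|\bigr|\bigr).
\]
By Jensen's inequality, the maximum of $\bigl|\log|X_n|\bigr|$ over $n\le t\eps^{-2}$ has expectation $O(\log(1/\eps))$. Together with \eqref{eq:res} and \eqref{eq:input}, this shows that
\begin{equation}\label{eq:mart}
f(\eps x_{\iota_n})-\eps^2\sum_{k<n}(\GG f-\gamma_{\iota_k}g)(\eps x_{\iota_k})
\end{equation}
differs from a martingale by an error whose maximum over $n\le t\eps^{-2}$ tends to zero in $L^1$.

Take $g=0$, and let $Y^\eps_t=\eps x_{\iota_n}$ with $n=\lfloor t\eps^{-2}\rfloor$. Optional stopping, applied to a cutoff $f$ at scale $R$, bounds the probability that $Y^\eps$ leaves $B_R$ before time $t$ by $CtR^{-2}+o(1)$. By \cite[Chapter 3, Theorems 9.1 and 9.4]{EK}, the family $Y^\eps$ is tight. Its jumps are $O(\eps)$, and every limit solves the martingale problem for $\GG$. So $Y^\eps$ converges to the Brownian motion with covariance $\Sigma_0$.

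\emph{Step 2. A law of large numbers.} Take $f=0$ in \eqref{eq:mart}, and call the resulting process $Z_n$. Its increments $Z_{k+1}-Z_k$ are $\FF_k$-measurable and $O(\eps^2)$. For $n\le t\eps^{-2}$ we have
\[
\E Z_n^2=2\sum_{k<n}\E\bigl[(Z_{k+1}-Z_k)\,\E(Z_n-Z_k\mid\FF_k)\bigr]+O(\eps^2)\to0.
\]
Choose $g=1$ on a large disc and use tightness. It follows that $n^{-1}\sum_{k<n}\gamma_{\iota_k}$ converges in probability to the weighted mean of $\gamma$, for every local $\gamma$. The same then holds for uniform limits of local sequences.

Next, let $G\in C^1(M)$ be such that its restriction to $M_i$ depends only on a patch of fixed radius at $x_i$. By Lemma \ref{lem:inv}, $h=\KK^{-1}(I-\Pi)G$ is well defined and has bounded norms $\|h\|_i$. Moreover $\gamma=G-(h-\LL h)$ is a uniform limit of local sequences, and $\bar G=(\bar h-P\bar h)+\gamma$. The integral of $\bar h-P\bar h$ over the scatterers in a large square is of the order of its perimeter. So the weighted mean of $\gamma$ is the $\mu$-mean of $G$. The sum $\sum_{k<n}(\bar h-P\bar h)(X_k)$ is a martingale with increments bounded in $L^2$, plus two boundary terms. Hence $n^{-1}\sum_{k<n}\bar G(X_k)$ converges in probability to the mean of $G$.

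For any $l$, the variable $G(T^{-k}x)$ is within $O(\theta^l)$ of its conditional expectation given $\FF_{k+l}$. The latter differs from $\bar G(X_k)$ by $l$ bounded martingale differences, each of which sums over $k<n$ to $O(\sqrt n)$ in $L^2$. Thus $n^{-1}\sum_{k<n}G(T^{-k}x)$ has the same limit.

\emph{Step 3. Physical time.} The length $\tau$ of the free flight is bounded above and below, is locally determined, and is continuous off a closed null set. It therefore lies between two functions $G$ as in Step 2 whose means are arbitrarily close. So the duration of the first $n$ flights, divided by $n$, converges in probability to the mean $\bar\tau>0$ of $\tau$. By monotonicity this law of large numbers is uniform on macroscopic time intervals. The particle stays within bounded distance of the last scatterer that it hit, so the asserted convergence holds with $\Sigma=\Sigma_0/\bar\tau$.

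\emph{Step 4. Isotropy.} The constant in Theorem \ref{thm:hom} is invariant under translation of $f$. Hence Step 1 also applies, with the same limit for $Y^\eps-Y^\eps_0$, when $\nu$ is the normalized restriction of $\mu$ to a component $M_i$ that varies with $\eps$. Suppose that a rotation $R$ preserves the collection of patches. The first $n$ collisions from a scatterer of $R\OO$ are then a translate of those from some scatterer of $\OO$. So $R\Sigma_0R^T=\Sigma_0$, which forces $\Sigma_0$ to be scalar unless $R=\pm I$.
\end{proof}

\section{Ergodic configurations are diffusive}\label{sec:random}

Theorem \ref{thm:red} applies to almost every realization in Theorem \ref{thm:random}. We need only establish \eqref{eq:input}. The ergodic theorem takes the place of Lemma \ref{lem:LP}, and an estimate of Meyers type \cite{Me} makes up for the missing rate.

\begin{proof}[Proof of Theorem \ref{thm:random}]
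By ergodicity, the countable collection of patches of integer radius at centroids is almost surely constant. To each such patch attach the counting measure of the centroids at which it occurs. By FLC, every local function is a finite sum of convolutions of these measures with compactly supported functions. The pointwise and mean ergodic theorems then show that, almost surely, the following hold for all local $F\in L^2_{\rm loc}$:
\begin{itemize}
\item[(i)] for each square $Q$, the averages of $F$ and $|F|^2$ over $\eps^{-1}Q$ converge as $\eps\to0$ to constants $\mean F$ and $\|F\|_*^2$;
\item[(ii)] $\|\omega_L*F-\mean F\|_*\to0$ as $L\to\infty$.
\end{itemize}
Fix such a realization.

By (ii), Lemma \ref{lem:helm} holds with $K\ge2$ depending on $F$. The iteration in Lemma \ref{lem:corr} then produces $A^0$, scales $r_k\ge2^k$ and correctors with $\|\nabla\varphi_j\|_*\le C$ whose residuals tend to zero in $\|\cdot\|_*$ as $k\to\infty$. Now follow the proof of Theorem \ref{thm:hom} with $k$ fixed and $\eps\to0$. By (i), \eqref{eq:prod} holds for each fixed $F$ once $\eps$ is small, and the terms that were $O(\eps r)$ tend to zero. The terms $\omega_r*F$ are controlled by (ii) and \eqref{eq:prod}. So \eqref{eq:energy} becomes
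\[
\lim_{k\to\infty}\ \limsup_{\eps\to0}\ \|v-v_\eps\|_\eps=0,
\]
and $\Sigma_0$ is positive definite as before. In particular the functions $V^\eps(y)=v(y/\eps)$ are bounded in $H^1$ and converge to $f$ in $L^2$.

Let $A^\eps$ be the correspondingly rescaled operator. By \eqref{eq:res} and \eqref{eq:A}, the function $V^\eps-\Div A^\eps\nabla V^\eps$ is bounded in $L^2$, and therefore in $W^{-1,p}$ for every finite $p\ge2$. The kernel bound following \eqref{eq:A} shows that the $A^\eps$ are uniformly bounded on every $L^p$. So the operators $I-\Div A^\eps\nabla:W^{1,p}\to W^{-1,p}$ are uniformly bounded for $4/3\le p\le4$, and they are uniformly invertible for $p=2$.

By Shneiberg's theorem \cite{Sh}, an operator that is bounded on a complex interpolation scale and invertible at an interior point is invertible at nearby points. The inverses are compatible, and the neighborhood and the bounds depend only on the norms involved. Hence $V^\eps$ is bounded in $W^{1,p}$ for some $p>2$, and so in $C^{\kappa}$ with $\kappa=1-2/p$. Since $w_i=V^\eps(\eps x_i)$, this gives the second part of \eqref{eq:input}. Combined with convergence in $L^2$ it gives the first.

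Steps 1--3 of \S\ref{sec:ip} now apply to the realization. The limiting covariance is a measurable and translation invariant function of $\OO$, and so it is almost surely constant.
\end{proof}

\end{document}
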